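# Decoding High-Rate Codes by Linear-Size Circuits, with Applications in Compressed Sensing

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the number of gates needed to correct worst-case errors and to reconstruct sparse signals. We construct explicit, asymptotically good codes whose encoder and decoder are both circuits with $O(n)$ gates. Spielman's codes have encoders of this size, but their linear-time decoder needs random-access memory, and their decoding circuits have $O(n\log n)$ gates.

The result extends to the high-rate regime and to compressed sensing (CS). For all $p\le n$, one integer matrix with $O(p\log(2n/p))$ rows can be applied with $O(n)$ gates, and inverted on all $p$-sparse signals with $O(n)$ gates. The constants are absolute, and the same circuits work over every finite field and over the real numbers. If a vanishing failure probability is allowed, $O(p)$ real measurements suffice.

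## I. Introduction

Verification decoding of low-density parity-check (LDPC) codes [1] uses only additions, subtractions and equality tests, so it also applies to real signals. Zhang and Pfister [2] determined how its thresholds scale as the rate approaches one. For random $p$-sparse signals of length $n$, they obtained $O(p)$ measurements with a constant variable degree $j$. For worst-case supports, their analysis gives $O(p\log(n/p))$ measurements when $j$ grows like $\log(n/p)$, assuming that no false verification occurs.

Such schemes are valued for their linear complexity, but this description hides two logarithms. First, the graph used for worst-case supports has about $n\log(n/p)$ edges. Second, the linear operation count charges only for nodes that are still active, and the input decides which nodes these are. A circuit has fixed wiring. The direct implementation therefore pays for every node in each of about $\log n$ iterations.

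The second logarithm has a long history. Gelfand, Dobrushin and Pinsker [3] showed that good codes can be encoded with $O(n)$ gates. Zyablov and Pinsker [4] corrected a constant fraction of errors with $O(n\log n)$ gates. Sipser and Spielman [5] and Spielman [6] reached linear time on a random-access machine, while their decoding circuits again have size $O(n\log n)$. We know of no earlier asymptotically good family with a decoding circuit of size $O(n)$.

In CS, expander matrices give uniform reconstruction from $O(p\log(n/p))$ measurements in $O(n\log(n/p))$ time [7], [8], [9]. Sublinear-time decoders are also known [10], [11]. They use random access and matrices of logarithmic column weight. Unlike ours, the decoders in [9], [10], [11] also handle approximately sparse signals.

This paper removes both logarithms. The main step is to store the active nodes so that an iteration becomes cheaper as they become rarer. A list is too expensive in the early iterations, because each address takes $\log n$ bits. Short offsets within fixed blocks fail as well, because the errors may fill a block. We instead use three partitions into blocks, and store each active node in one of its three blocks. Any two partitions interact only locally, which makes communication cheap. All three together expand, which lets us avoid overflow.

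The partitions come from coset geometries of the kind used by Ershov and Jaikin-Zapirain [12] and by Kaufman and Oppenheim [13]. As in [14], [15], we exploit the fact that left and right multiplication in a group commute. The closest earlier work on moving sparse data through circuits is that of Pippenger [16] and of Asharov, Lin and Shi [17], whose compaction circuits are within a factor $\mathrm{poly}(\log^* n)$ of linear size.

### A. Main Contribution

1. We show that, on suitable Cayley graphs, every local message-passing rule whose active set shrinks geometrically can be run to completion by a linear-size circuit.
2. We deduce that good codes can be both encoded and decoded by linear-size circuits.
3. We attain the optimal high-rate scaling of the redundancy with a number of gates per symbol that is independent of the rate. For CS, this gives uniform reconstruction with no assumption about false verification.

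### B. Structure of the Paper

Section II fixes the model and collects tools, and Section III lists the results. Section IV proves the simulation theorem, which Section V applies to codes. Section VI treats high rates and CS. Section VII compares the results with information-theoretic limits, and Section VIII concludes. The appendices prove the lemmas of Section II.

## II. Background on Coding, CS and Circuits

### A. Signal Model and Circuit Model

Symbols lie in an abelian group $\mathcal A$, such as $\mathbb F_2$, $\mathbb F_q$ or $\mathbb R$. The number of non-zero entries of $x$ is $\mathrm{wt}(x)$. Logarithms have base 2.

A *circuit* is an acyclic network whose wires carry bits or symbols. Its *size* is its number of gates, which are of the following kinds:

- two-input Boolean gates, constant bits and the zero symbol;
- the sum or difference of two symbols;
- the test of whether a symbol is zero;
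- the mask, which passes a symbol or outputs zero according to a bit.

Our circuits do not depend on $\mathcal A$, except in Theorem 14, which also multiplies by real constants. For a fixed finite alphabet, they are ordinary Boolean circuits up to a constant factor in size.

### B. Encoding and Decoding

A bipartite multigraph with variable degree $j$ is an *$(s,\epsilon)$-expander* if every set of $u\le s$ variable nodes meets at least $(1-\epsilon)ju$ check nodes. The following counting argument is standard [6], [7].

**Lemma 1.** *In an $(s,\epsilon)$-expander with $\epsilon j\ge1/2$, let $T$ be a set of variable nodes and $W$ a set of check nodes, with $|T|+|W|\le s/2$. Call an edge* blocked *if its check node lies in $W$ or is met by a different edge leaving $T$. Then at most $(|T|+|W|)/3$ variable nodes have $8\epsilon j$ or more blocked edges.*

*Proof:* See Appendix A. ∎

We use this special case of the lossless expanders of Capalbo, Reingold, Vadhan and Wigderson [18]. There are constants $j_0$ and $\beta\in(0,1/16]$ such that, for each power of two $k\ge16$, one can construct in polynomial time a $(2\beta k,1/16)$-expander with $k$ variable nodes, $k/16$ check nodes and degree $j\le j_0$. Let $M_k$ be its matrix. Some two variable nodes share a check, so expansion forces $j\ge8$ whenever $\beta k\ge1$.

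Suppose we are given $M_ke$ with the checks in $W$ corrupted. In a *majority round*, each variable node outputs the value seen on more than half of its edges, or zero if there is no such value. This takes $O(k)$ gates. With $T$ the support of $e$, an unblocked edge shows the true value of its variable. By Lemma 1, the output $\hat e$ satisfies

$$\mathrm{wt}(e-\hat e)\le\frac{\mathrm{wt}(e)+|W|}{3}\qquad\text{if }\mathrm{wt}(e)+|W|\le\beta k.\tag{1}$$

### C. Analysis Tools

Let $Q=2^{2^L}$ with $L\ge6$. Put $G=\mathrm{SL}_3(\mathbb F_Q)$ and $N=|G|$, so that $Q^8/2\le N\le Q^8$. A *scale* is a number $r=2^{2^i}$ with $6\le i\le L$. The fields $\mathbb F_r$ are nested subfields of $\mathbb F_Q$.

Fix $\theta$ with $\mathbb F_Q=\mathbb F_2[\theta]$. Let $e_{ab}(u)$ be the elementary matrix with $u$ in position $(a,b)$, and define

$$h_1(u)=e_{12}(u),\quad h_2(u)=e_{23}(u),\quad h_3(u)=e_{31}(\theta u),\qquad H_a(r)=h_a(\mathbb F_r).$$

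For $a\ne b$, matrix multiplication gives

$$h_a(u)h_b(v)=z_{ab}(uv)\,h_b(v)h_a(u).\tag{2}$$

Here $z_{ab}(y)$ is $e_{13}(y)$, $e_{21}(\theta y)$ or $e_{32}(\theta y)$ for the pairs $\{1,2\}$, $\{2,3\}$ and $\{1,3\}$, respectively. It commutes with $H_a(r)$ and $H_b(r)$. These two subgroups therefore generate a group of order only $r^3$, whose elements have the unique form

$$h_a(u)\,z_{ab}(y)\,h_b(v),\qquad u,y,v\in\mathbb F_r.\tag{3}$$

In contrast, the three subgroups together mix all of $G$. The next lemma follows the method of [12], which builds on work of Dymara and Januszkiewicz.

**Lemma 2.** *In a finite-dimensional unitary representation of $G$, let $P_a$ be the average over $H_a(r)$ and $P_G$ the average over $G$. For every ordering $(a,b,c)$ of $(1,2,3)$,*
$$\|P_cP_bP_a-P_G\|^2\le40/r.$$

*Proof:* See Appendix B. ∎

Our last tool is the usual method of communicating through a sorting network.

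**Lemma 3.** *Let records be divided in advance into ordered groups of size at most $M$. Each record has a key of $O(\log M)$ bits. Its value consists of $O(1)$ symbols and $O(1)$ integers of $O(\log M)$ bits. With $(\log M)^{O(1)}$ gates per record, every record can learn the sum of the values in its group that have its key, and the part of this sum due to earlier records.*

*Proof:* See Appendix C. ∎

In particular, records with equal keys can be counted or ranked, and one of them can broadcast to the others.

## III. Main Results

The constants in (i)–(iv) are absolute.

(i) [LDPC] There are explicit LDPC matrices with at most $n/2$ rows for which a circuit of size $O(n)$ recovers every vector of weight at most $\delta_0n$ from its syndrome (Theorem 8).

(ii) [Good codes] There are explicit codes of rate $1/4$ that correct a constant fraction of worst-case errors with encoding and decoding circuits of linear size (Theorem 9).

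(iii) [High rate, uniform CS] For all $1\le p\le n$, there is an integer matrix with $O(p\log(2n/p))$ rows that is applied, and inverted on all $p$-sparse vectors, by circuits of size $O(n)$ (Theorem 10).

(iv) [Constant oversampling] Over $\mathbb R$, random circuits of size $O(n)$ take $O(p)$ measurements and reconstruct any fixed $p$-sparse signal with probability $1-O(p^{-1/2})$ (Theorem 14).

(v) [Capacity] On every discrete memoryless channel, every rate below capacity is achievable with linear-size Boolean circuits and exponentially small block error probability (Corollary 15).

## IV. Linear-Size Circuits Via Sparse Simulation

Fix $u_1,\dots,u_d\in G$ and a rule $f:(\mathcal A^w)^d\to\mathcal A^w$ with $f(0)=0$. We assume that $d$, $w$ and the circuit size of $f$ are bounded independently of $Q$. Starting from $z_0:G\to\mathcal A^w$, define

$$z_{t+1}(g)=f\big(z_t(u_1g),\dots,z_t(u_dg)\big).\tag{4}$$

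In this section, the weight of a function on $G$ counts the points where it is non-zero.

**Theorem 4.** *There is a circuit of size $O(N)$ that maps $z_0$ to $\sum_{t\ge0}z_t$ whenever $\mathrm{wt}(z_t)\le2^{-t}N$ for all $t$.*

The proof rests on two lemmas. At scale $r$, an *$a$-line* is a coset $gH_a(r)$. Put $\ell(r)=r^{7/8}$. A *sweep* of a set $E\subseteq G$ has three steps, $a=1,2,3$. In step $a$, every $a$-line that contains at most $\ell(r)$ remaining points of $E$ removes all of them.

**Lemma 5.** *If $|E|\le N/r$, then a sweep at scale $r$ leaves at most $r^{-1/8}|E|$ points.*

*Proof:* Let $E_0=E$, and let $E_a$ be the set left after step $a$. In the right regular representation, $P_a$ averages over $a$-lines. Thus $1_{E_a}\le r^{1/8}P_a1_{E_{a-1}}$ pointwise, and so $P_3P_2P_11_E\ge r^{-3/8}$ on $E_3$. Also $P_G1_E\le1/r\le r^{-3/8}/2$. Lemma 2 gives

$$\tfrac14r^{-3/4}|E_3|\le\|(P_3P_2P_1-P_G)1_E\|^2\le40|E|/r.$$

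Hence $|E_3|\le160r^{-1/4}|E|$. The claim follows because $r^{1/8}\ge256$. ∎

We now describe how sparse functions are stored. Fix a base point on every line. An *array* of direction $a$ and scale $r$ has $O(\ell(r))$ slots for each $a$-line. A slot is either empty or holds a point of its line together with a value in $\mathcal A^w$. The point is specified by its offset in $\mathbb F_r$ from the base point.

A *table* consists of $O(1)$ arrays of one scale. It represents the function whose value at $g$ is the sum of the values in the slots holding $g$. It has $O(Nr^{-1/8})$ slots, each using $O(\log r)$ wires. A table is *standard* if it has one array per direction, with exactly $\ell(r)$ slots per line.

**Lemma 6.** *Let $r$ and $r'\in\{\sqrt r,r,r^2\}$ be scales, with minimum $r_-$ and maximum $r_+$. Given a table of scale $r$ representing $x$, circuits of size $Nr_-^{-1/8}(\log r)^{O(1)}$ can do the following.*

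*(a) Rewrite the table so that each point in the support of $x$ occupies exactly one slot, and all other slots are empty.*

*(b) Produce a standard table of scale $r'$ representing $x$, provided that $\mathrm{wt}(x)\le N/r'$.*

*Proof:* For directions $a,b$, possibly equal, a *cell* is a coset $g\langle H_a(r_+),H_b(r_+)\rangle$. It has at most $r_+^3$ points. Every $a$-line and $b$-line of either scale lies in a single cell, so two such lines that meet lie in the same cell.

Fix a base point in each cell, and name its points by the coordinates (3) over $\mathbb F_{r_+}$. If $a=b$, use the single coordinate $v$. A slot finds the name of its point by multiplying a hard-wired group element by its offset. The $b$-line of scale $r'$ through that point is named by reducing $v$ modulo the subspace $\mathbb F_{r'}$. Both computations take $(\log r)^{O(1)}$ gates.

We may therefore apply Lemma 3 to any two directions, with the cells as groups and with points or lines as keys. No address of length $\log N$ is needed.

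*Step 1: merging.* Apply Lemma 3 to each pair of arrays, with points as keys. Every slot learns the value of $x$ at its point, and whether an earlier slot of the table holds the same point. Keep only the first slot for each point where $x$ is non-zero, and store the value of $x$ there. This proves (a).

For (b), we give each support point a label in $\{1,2,3\}$ so that every $b$-line of scale $r'$ contains at most $\ell(r')$ points labeled $b$. All sweeps below have scale $r'$.

*Step 2: sweeps on the table.* Perform 32 sweeps of the support, and label each removed point by the direction that removes it.

To implement step $b$ of a sweep, attach a counter to each of the $N/r'$ lines of direction $b$. Using cells, each array reports to each counter how many of its unlabeled points lie on that line. The counter adds the $O(1)$ reports and returns the total in the same way.

Let $E$ be the set still unlabeled. By Lemma 5,

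$$|E|\le (r')^{-4}N/r'\le r_+^{-2}N/r'.\tag{5}$$

*Step 3: sweeps on quotients.* Sweeping the table until $E$ is empty would be too expensive. Instead, we repeatedly enlarge the set so that it has a shorter description.

The upper unitriangular matrices form a 2-group of order $Q^3$. It contains a chain of subgroups $K_0<K_1<\dots<K_s$ with $|K_0|=r_+^2$, $|K_s|=Q^3$ and all successive indices equal to 2. Put $K_i=K_s$ for $i>s$.

Let $B_0=K_0E$. Let $B_i'$ be what remains after one sweep of $B_i$, and let $B_{i+1}=K_{i+1}B_i'$. Left multiplication maps $b$-lines to $b$-lines. Hence $B_i$, $B_i'$ and the intermediate sets of this sweep are unions of cosets $K_ig$.

By (5), $|B_0|\le N/r'$. A sweep at least halves the set, and an enlargement at most doubles it. Thus $|B_i|\le N/r'$ for all $i$. After stage $s$ there are no enlargements, so the set becomes empty within $\log N+1$ further stages.

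Store $B_i$ using one bit per coset $K_ig$. Each coset counts the remaining points on a line through $g$ with $O(r')$ gates. All these sweeps together have size

$$O\Big(\sum_{i\le s}\frac{Nr'}{2^ir_+^2}+\frac{Nr'\log N}{Q^3}\Big)=O(N/r').$$

Define labels backwards in $i$. A point of $B_i$ removed at stage $i$ receives the direction that removed it. Any other point of $B_i$ inherits its label in $B_{i+1}$. These labels are constant on cosets $K_ig$ and cost $O(1)$ gates per coset. Each point of $E$ takes its label in $B_0$.

It remains to connect the table to the cosets of $K_0$. For an array of direction $a$, group its slots by the double cosets $K_0gH_a(r)$, with a fixed representative $g$ for each. A group has $r^{O(1)}$ slots. Add to it one register for each $u\in\mathbb F_r$, standing for the coset $K_0gh_a(u)$. There are at most $Nr/|K_0|\le N/r_+$ registers in all.

A line in this double coset has a base point in $K_0gh_a(u_0)$ for some hard-wired $u_0$. A slot on it with offset $u$ therefore uses the key $u_0+u$. Lemma 3 tells each register whether a point of $E$ has its key. Taking the OR of all registers that stand for the same coset gives $B_0$. The labels return to the slots by the same route.

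*Step 4: the load bound.* Throughout Steps 2 and 3, the original support points that have never been removed belong to the set being swept. Each original point is labeled at its first removal. When a $b$-line removes points, it removes at most $\ell(r')$ of them, and these include all its original points that have not been removed before. Later enlargements cannot create new original points. So each $b$-line labels original points on at most one occasion, and it labels at most $\ell(r')$ of them.

*Step 5: moving the values.* Number the points labeled $b$ on each $b$-line consecutively. Ranks within one input array come from Lemma 3. The counts in earlier arrays come from line counters, as in Step 2. Then use (line, number) as a key to send each point and its value to the corresponding output slot.

We have applied Lemma 3 a bounded number of times, each time to $O(Nr_-^{-1/8})$ records in groups of size $r^{O(1)}$. This gives the stated size. ∎

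*Proof of Theorem 4:* Compute $z_0,\dots,z_{65}$ directly with $O(N)$ gates. For $t\ge65$, let $r(t)$ be the largest scale not exceeding $2^{t-1}$. Both $z_t$ and $y_t=\sum_{t'\ge t}z_{t'}$ have weight at most $2^{1-t}N\le N/r(t)$. They vanish for $t>\log N$.

At the constant scale $r(65)=2^{64}$, the dense representation of $z_{65}$ is already an array. Lemma 6 converts it to a standard table.

Suppose we have a standard table for $z_t$. Left multiplication by $u_i^{-1}$ permutes the lines of each direction and adds a constant to the offsets on each line. This gives a table for $g\mapsto z_t(u_ig)$. Place its values in the $i$-th block of $(\mathcal A^w)^d$ and take the union over $i$. The result represents the argument of $f$ in (4).

Apply Lemma 6(a), and then apply $f$ in every occupied slot. Since $f(0)=0$, we obtain a table for $z_{t+1}$. Lemma 6(b) makes it standard at scale $r(t+1)$.

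Next, compute the $y_t$ in decreasing order of $t$. Convert the table for $y_{t+1}$ to scale $r(t)$, take its union with the table for $z_t$, and make the result standard. Finally, expand $y_{65}$ into dense form and add $z_0+\dots+z_{64}$, using $O(N)$ gates.

A scale $r$ serves $O(\log r)$ values of $t$. This also holds for $r=Q$, because $\log N\le8\log Q$. The total size is therefore

$$O(N)+N\sum_{r}r^{-1/8}(\log r)^{O(1)}=O(N).\qquad∎$$

*Remark 7.* The simulation is exact, and the support of $z_t$ may be any set of the permitted size. The circuit can be constructed in time polynomial in $N$.

## V. Linear-Size Decoding of Codes

### A. Syndrome Decoding of LDPC Codes

**Theorem 8.** *There are constants $J$ and $\delta_0\in(0,1/2]$ with the following property. For every $n$, one can construct in polynomial time a non-negative integer matrix $\Phi_n$ with $\lfloor n/2\rfloor$ rows and column sums at most $J$, together with a circuit of size $O(n)$ that maps $\Phi_ne$ to $e$ whenever $\mathrm{wt}(e)\le\delta_0n$.*

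*Proof:* We apply Theorem 4 to Zémor's decoder [19] for a Tanner code.

*The code.* Fix a constant scale $r_0$ with $\lambda=\sqrt{40/r_0}\le\beta/4$, and let $Q\ge r_0$. Let $S$ be the list of the $k=r_0^3$ products $g_3g_2g_1$ with $g_a\in H_a(r_0)$. Note that $\beta k\ge1$.

The variables are the $n_Q=kN$ pairs $(g,s)\in G\times S$. The variable $(g,s)$ occupies position $s$ in the left constraint $g$ and in the right constraint $sg$. Each constraint applies $M_k$ to its $k$ variables. The resulting matrix has $n_Q/8$ rows and column sums at most $2j_0$.

By Lemma 2 for the left regular representation, the number of variables joining a set $X$ of left constraints to a set $Y$ of right constraints is at most

$$k\big(|X||Y|/N+\lambda\sqrt{|X||Y|}\big).\tag{6}$$

*The iteration.* The local decoder performs $\log k$ majority rounds, updating its syndrome after each one. By (1), it corrects any $\beta k$ errors. It has constant size and maps zero to zero.

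One iteration runs this decoder at all left constraints and then at all right constraints. After each half, the corrections are subtracted from the syndromes. Let $e_t$ be the residual error after $t$ iterations, and assume that $\mathrm{wt}(e)\le\beta N/7$.

Let $X_i$ be the set of constraints that see more than $\beta k$ errors when decoded in half-iteration $i$. Afterwards, all errors belong to constraints in $X_i$. We have $|X_1|\le\mathrm{wt}(e)/(\beta k)\le\beta N/2$. If $|X_i|\le\beta N/2$, then (6) gives

$$\beta|X_{i+1}|\le\tfrac\beta2|X_{i+1}|+\lambda\sqrt{|X_i||X_{i+1}|},$$

and so $|X_{i+1}|\le|X_i|/4$. It follows that $\mathrm{wt}(e_t)\le4^{-t}\mathrm{wt}(e)/\beta$ for all $t\ge0$.

Let $z_t(g)$ have three components: the two syndromes of $e_t$ at the constraints named $g$, and the entries of $e_{t-1}-e_t$ on $\{g\}\times S$. For $t=0$, the last component is zero. The next state at $g$ depends only on the current states at $ug$, where $u$ is $1$, $s$, $s^{-1}$ or $s^{-1}s'$ with $s,s'\in S$. The rule is independent of $g$ and $Q$, so it has the form (4). For $t\ge1$,

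$$\mathrm{wt}(z_t)\le3\,\mathrm{wt}(e_t)+\mathrm{wt}(e_{t-1})\le7\cdot4^{-t}\mathrm{wt}(e)/\beta\le2^{-t}N.$$

Theorem 4 computes $\sum_tz_t$, whose last component is $e$. Thus, at length $n_Q$, a linear-size circuit corrects a fraction $\delta_1=\beta/(7k)$ of errors.

*Other lengths.* Given $n$, take the largest $n_Q\le n$ and put $v=\lceil n/n_Q\rceil$. Since $n_{Q^2}/n_Q\le4N\le n_Q$, we have $v\le n_Q$. Pad the length to $vn_Q\le2n$.

Partition the positions into $v$ consecutive intervals of length $n_Q$, and also into residue classes modulo $v$. Apply the matrix above to every part of both partitions. This gives at most $n/2$ rows and column sums at most $J=4j_0$. Add zero rows if needed.

Decode the intervals first. At most $\delta_0v/\delta_1$ of them can fail. A residue class meets each interval in at most $2n_Q/v$ positions, so it now contains at most $2\delta_0n_Q/\delta_1$ errors. If $\delta_0\le\delta_1^2/2$, updating the syndromes and decoding the residue classes removes all remaining errors. Lengths below the smallest $n_Q$ are covered by decreasing $\delta_0$. ∎

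### B. Codes with Linear-Size Encoders and Decoders

**Theorem 9.** *There is a constant $\alpha>0$ such that, for every power of two $b$, one can construct in polynomial time an integer linear code $C_b:\mathcal A^b\to\mathcal A^{4b}$ that is encoded, and decoded from any $\alpha b$ errors, by circuits of size $O(b)$.*

*Proof:* We use Spielman's recursion [6], with Theorem 8 in its last step. Put $\alpha=\min\{\beta,\delta_0\}$. If $\alpha b<1$, pad the message with zeros. Otherwise, define

$$y=C_{b/2}(\Phi_bx),\qquad C_b(x)=(x,\;y,\;M_{2b}y),$$

padded to length $4b$.

Suppose at most $\alpha b$ symbols are corrupted. The second and third parts give the syndrome of the error in $y$, apart from the corrupted checks. By (1), one majority round leaves at most $\alpha b/3$ errors in $y$. The decoder of $C_{b/2}$ therefore returns $\Phi_bx$. Comparing this with the received first part gives the exact syndrome of the error in $x$, and Theorem 8 recovers that error.

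Both circuit sizes satisfy $T(b)\le T(b/2)+O(b)$, so they are $O(b)$. ∎

## VI. High-Rate Scaling

### A. Uniform Reconstruction

**Theorem 10.** *For all $1\le p\le n$, there is an integer matrix $\Psi$ with $O(p\log(2n/p))$ rows such that circuits of size $O(n)$ compute $\Psi x$ from $x$, and recover $x$ from $\Psi x$ whenever $\mathrm{wt}(x)\le p$.*

The next lemma reduces exact recovery to the removal of a constant fraction of the errors. Vectors are now divided into blocks of $\Lambda$ symbols, and weight counts non-zero blocks.

**Lemma 11.** *Let $\nu$ and $p\le\delta_0\nu$ be powers of two. For $0\le i\le\log p$, put $\nu_i=2^{-i}\nu$ and $p_i=2^{-i}p$. Suppose that $S_i$ is a linear map on $(\mathcal A^\Lambda)^{\nu_i}$, and that an estimator given $S_ix$ with $\mathrm{wt}(x)\le p_i$ returns $\hat x$ with*

$$\mathrm{wt}(x-\hat x)\le p_i/(2J).$$

*Suppose that $S_i$ and its estimator have size $O(2^{-i/2}\nu\Lambda)$. Define*

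$$\Psi_ix=(S_ix,\;\Psi_{i+1}\Phi_{\nu_i}x),$$

*where $\Psi_{\log p+1}$ is empty. Then circuits of size $O(\nu\Lambda)$ compute $\Psi_0$ and invert it on all vectors of weight at most $p$.*

*Proof:* A geometric sum shows that $\Psi_i$ has size $O(2^{-i/2}\nu\Lambda)$. To decode at level $i$, compute $\hat x$ and subtract $\Psi_i\hat x$ from the measurements. For $e=x-\hat x$, this yields $\Psi_{i+1}\Phi_{\nu_i}e$.

The vector $\Phi_{\nu_i}e$ has weight at most $p_i/2$. It is therefore recovered by level $i+1$, or is zero if $p_i=1$. Since $\mathrm{wt}(e)\le\delta_0\nu_i$, Theorem 8 over the alphabet $\mathcal A^\Lambda$ recovers $e$ with $O(\nu_i\Lambda)$ gates over $\mathcal A$. Output $\hat x+e$. The costs of the levels again form a geometric sum. ∎

*Proof of Theorem 10:* Let $\Lambda$ be the least power of two that is at least $\max\{8/\alpha,\log(2n/p)\}$. If $n\le2p\Lambda/\delta_0$, use the identity matrix. Otherwise, round $p$ up to a power of two, and pad $x$ to $\nu$ blocks, where $\nu$ is the least power of two with $\nu\Lambda\ge n$. Then $p\le\delta_0\nu$ and $\nu/p\le2^\Lambda$.

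Put $j=4\Lambda$ and $\epsilon=\alpha/32$, so that $\epsilon j\ge1$ and $8\epsilon j=\alpha\Lambda$. At level $i$, take $j$ layers of $Kp_i$ check nodes, where $K$ is a large constant. Join each block to one uniformly random check in every layer.

Expose the edges of a set of $u\le2p_i$ blocks one at a time. Each meets a previously used check with conditional probability at most $u/(Kp_i)$. The probability that some set of size $u$ has $\epsilon ju$ or more repetitions is at most

$$\left[\frac{\mathrm e\nu_i}{u}\,2^j\Big(\frac{u}{Kp_i}\Big)^{\epsilon j}\right]^u\le\left[\frac{\mathrm e\nu}{2p}\,2^j\Big(\frac2K\Big)^{\epsilon j}\right]^u\le4^{-u}.$$

These bounds sum to less than one. Fix an outcome that is a $(2p_i,\epsilon)$-expander.

We distribute coded symbols over this graph, in the manner of [20], [10]. Each block is encoded by $C_\Lambda$ and sends its $4\Lambda$ code symbols to its checks, one per layer. Each check adds what it receives. This defines $S_i$, which has $4K\Lambda p_i$ outputs and size $O(\nu_i\Lambda)$.

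To estimate a block, apply the decoder of $C_\Lambda$ to its checks. Let $T$ be the set of non-zero blocks and let $W$ be empty. The estimate is correct if fewer than $\alpha\Lambda$ edges of the block are blocked. By Lemma 1, at most $|T|/3$ blocks are estimated incorrectly.

Repeating this $\lceil\log_3(2J)\rceil$ times on the residual gives the estimator required by Lemma 11. Its size is $O(\nu_i\Lambda)$ by Theorem 9. The total number of rows is $\sum_i4K\Lambda p_i=O(p\Lambda)$. ∎

**Corollary 12.** *For all $1\le p\le n$, there is a systematic linear code with $n$ message symbols and $O(p\log(2n/p))$ redundant symbols that is encoded, and decoded from any $p$ errors, by circuits of size $O(n)$.*

*Proof:* Pad $\Psi x$ to length $b$, the least power of two that is at least both its length and $p/\alpha$. Transmit $(x,C_b(\Psi x))$. The decoder recovers $\Psi x$ by Theorem 9, and then the error in the first part by Theorem 10. Since $b=O(p\log(2n/p))=O(n)$, the bounds follow. ∎

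*Remark 13.* The measurement matrix $C_b\Psi$ allows exact recovery of every $p$-sparse real signal even when a fraction $\alpha/4$ of the measurements is corrupted arbitrarily.

### B. Constant Oversampling

The constant oversampling ratio of [2] can also be attained with fixed wiring, at every sparsity level.

**Theorem 14.** *Let $\mathcal A=\mathbb R$, and allow multiplication by constants. For all $1\le p\le n$, there is a random matrix with $O(p)$ rows, with measurement and reconstruction circuits of size $O(n)$, such that each $p$-sparse signal is recovered with probability $1-O(p^{-1/2})$.*

*Proof:* Round $n$ and $p$ up to powers of two. Use the identity if $p>\delta_0n$. Otherwise, apply the construction of Lemma 11 with $\Lambda=1$ and $\nu=n$.

At level $i$, take two layers of $m_i=\lceil16\mathrm eJ\,2^{i/2}p_i\rceil$ checks. Each coordinate joins one random check per layer, with an independent weight uniform on $[1,2]$. Then $\sum_im_i=O(p)$, and the size condition of Lemma 11 holds.

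The estimator uses a matching rule of the kind in [1]. A coordinate divides each of its two check values by its own edge weight. It outputs the common value if the two ratios agree, and zero otherwise.

If a check contains another non-zero coordinate, its ratio has a continuous distribution independent of the other ratio. Almost surely, therefore, the only errors left are non-zero coordinates that share a check with another non-zero coordinate. Their number is at most twice the number of repetitions among the at most $2p_i$ edges of the support.

Put $u=\lfloor p_i/(4J)\rfloor+1$. The estimator fails with probability at most

$$\binom{2p_i}{u}\Big(\frac{p_i}{m_i}\Big)^u\le\Big(\frac{8\mathrm eJp_i}{m_i}\Big)^u\le2^{-i/2}\,2^{-p_i/(4J)}.$$

The vector presented to level $i$ depends only on the signal and the earlier levels, so it is independent of $S_i$. The total failure probability is at most

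$$p^{-1/2}\sum_i\sqrt{p_i}\,2^{-p_i/(4J)}=O(p^{-1/2}).\qquad∎$$

## VII. Information Theory and Sparse CS

A binary matrix with $m$ rows that distinguishes all vectors of weight at most $p$ satisfies

$$m\ge\log\sum_{i\le p}\binom ni\ge\max\{p,\;p\log(n/p)\}\ge\tfrac12p\log(2n/p).$$

Sphere packing gives the same bound on the redundancy of a binary code. Moreover, a reconstruction circuit has $m$ inputs and $n$ distinct outputs, so it needs at least $n-m$ gates. Over $\mathbb F_2$, Theorem 10 is thus optimal up to constants in both rows and gates whenever $m\le n/2$. Over $\mathbb R$, at least $p$ linear measurements are needed even when the support is known, which matches Theorem 14.

**Corollary 15.** *For every discrete memoryless channel and every rate $R$ below its capacity, there are codes of length $n\to\infty$ and rate at least $R$, with Boolean encoding and decoding circuits of size $O(n)$ and block error probability $2^{-\Omega(n)}$. The constants depend on the channel and on $R$.*

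*Proof:* We use Forney's concatenation [21]. Choose $R_1<1$ with $R/R_1$ below capacity. For some $\delta>0$, Corollary 12 provides binary outer codes of rate at least $R_1$ that correct a fraction $\delta$ of errors.

By the channel coding theorem, there is a fixed inner code of rate at least $R/R_1$ and maximal error probability at most $\delta/2$. Its encoder and decoder have constant size. By Hoeffding's inequality, more than a fraction $\delta$ of the inner blocks fail with exponentially small probability. Outside this event, the outer decoder succeeds. ∎

## VIII. Conclusion

A constant fraction of worst-case errors can be corrected with a constant number of gates per symbol. This number need not grow as the rate approaches one, even when the redundancy has optimal order. The same circuits give uniform reconstruction of strictly-sparse real signals.

The results are asymptotic, and the constants are far too large for practical use. The graphs in Theorem 10 are chosen at random, while Theorems 4, 8 and 9 are explicit. Over the real numbers, we assume exact arithmetic and treat gross measurement errors but not dense noise. We do not know whether linear-size circuits can give uniform real reconstruction from $O(p)$ measurements, or whether the number of gates per bit in Corollary 15 can be made independent of the gap to capacity.

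## Appendix A: Proof of Lemma 1

Put $h=|T|+|W|$. If $h=0$, no edge is blocked. Otherwise, suppose that $B$ consists of $\lfloor h/3\rfloor+1\le h$ nodes, each with at least $8\epsilon j$ blocked edges. Then $|B\cup T|\le s$.

By expansion, at most $2\epsilon j|B\cup T|$ of the edges leaving $B\cup T$ share their check with another such edge. Every other blocked edge leaving $B$ is the only such edge at a node of $W$. Therefore

$$8\epsilon j|B|\le2\epsilon j(|B|+|T|)+|W|\le2\epsilon j(|B|+h).$$

This gives $|B|\le h/3$, a contradiction. ∎

## Appendix B: Proof of Lemma 2

We first show that the three subgroups generate $G$. Let $I_{ab}$ be the additive group of those $u$ for which $e_{ab}(u)$ is generated. Commutators give $I_{ab}I_{bc}\subseteq I_{ac}$ for distinct $a,b,c$.

We have $1\in I_{12}$, $1\in I_{23}$ and $\theta\in I_{31}$, and hence $\theta\in I_{21}\cap I_{32}$. If $u\in I_{12}$, then $u\in I_{13}$, and so $u\theta\in I_{12}$. Thus $I_{12}=\mathbb F_2[\theta]=\mathbb F_Q$. The same inclusions then show, in order, that $I_{13}$, $I_{32}$, $I_{23}$, $I_{21}$ and $I_{31}$ equal $\mathbb F_Q$. Elementary matrices generate $G$.

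Now restrict to the orthogonal complement of the $G$-invariant vectors. Put $\eta=r^{-1/2}\le1/4$, $R_a=I-P_a$ and $D=R_1+R_2+R_3$. By the previous paragraph, $D$ is positive definite.

Fix $a\ne b$, and decompose the space according to the characters $\psi$ of $z_{ab}(\mathbb F_r)$. Both subgroups preserve each component.

- If $\psi$ is trivial, then $P_a$ and $P_b$ commute by (2). Hence $R_a+R_b$ has eigenvalues in $\{0,1,2\}$.
- If $\psi$ is non-trivial, then (2) gives $P_ah_b(v)P_a=\psi(uv)P_ah_b(v)P_a$ for all $u\in\mathbb F_r$. This operator therefore vanishes for $v\ne0$. Averaging over $v$ gives $P_aP_bP_a=P_a/r$, so $\|P_aP_b\|\le\eta$. Two orthogonal projections satisfy $\|P_a+P_b\|\le1+\|P_aP_b\|$, and hence $R_a+R_b\succeq(1-\eta)I$.

On the whole space, we obtain

$$\|P_aP_b-P_bP_a\|\le2\eta,\qquad(R_a+R_b)^2\succeq(1-\eta)(R_a+R_b).$$

Summing the second inequality over the three pairs gives $D^2+D\succeq2(1-\eta)D$. Since $D$ is positive definite, $D\succeq(1-2\eta)I\succeq I/2$.

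Let $P=P_cP_bP_a$. The commutator bound gives $R_cP=0$, $\|R_bP\|\le2\eta$ and $\|R_aP\|\le4\eta$. For every vector $\phi$,

$$\tfrac12\|P\phi\|^2\le\langle P\phi,DP\phi\rangle=\sum_i\|R_iP\phi\|^2\le20\eta^2\|\phi\|^2.\qquad∎$$

## Appendix C: Proof of Lemma 3

Attach to each record its index within its group. Sort each group by (key, index) with Batcher's network [22]. This uses $O(\log^2M)$ comparators per record, each of size $O(\log M)$.

Records with equal keys are now consecutive. In pass $i=0,\dots,\lceil\log M\rceil$, every record adds the running sum of the record $2^i$ places earlier if their keys agree. This computes the prefix sums for each key. The reverse procedure gives the suffix sums, and hence the totals. Sorting by index returns the results to their original positions. ∎

## References

[1] M. Luby and M. Mitzenmacher, "Verification-based decoding for packet-based low-density parity-check codes," *IEEE Trans. Inf. Theory*, 2005.

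[2] F. Zhang and H. D. Pfister, "Verification decoding of high-rate LDPC codes with applications in compressed sensing," arXiv:0903.2232.

[3] S. I. Gelfand, R. L. Dobrushin and M. S. Pinsker, "On the complexity of coding," *Proc. 2nd Int. Symp. Inf. Theory*, 1973.

[4] V. V. Zyablov and M. S. Pinsker, "Estimation of the error-correction complexity for Gallager low-density codes," *Probl. Inf. Transm.*, 1975.

[5] M. Sipser and D. A. Spielman, "Expander codes," *IEEE Trans. Inf. Theory*, 1996.

[6] D. A. Spielman, "Linear-time encodable and decodable error-correcting codes," *IEEE Trans. Inf. Theory*, 1996.

[7] W. Xu and B. Hassibi, "Efficient compressive sensing with deterministic guarantees using expander graphs," *Proc. ITW*, 2007.

[8] S. Jafarpour, W. Xu, B. Hassibi and R. Calderbank, "Efficient and robust compressed sensing using optimized expander graphs," *IEEE Trans. Inf. Theory*, 2009.

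[9] P. Indyk and M. Ružić, "Near-optimal sparse recovery in the $L_1$ norm," *Proc. FOCS*, 2008.

[10] A. C. Gilbert, Y. Li, E. Porat and M. J. Strauss, "For-all sparse recovery in near-optimal time," arXiv:1402.1726.

[11] N. Fischer and V. Nakos, "$\ell_2/\ell_2$ sparse recovery via weighted hypergraph peeling," arXiv:2510.20361.

[12] M. Ershov and A. Jaikin-Zapirain, "Property (T) for noncommutative universal lattices," *Invent. Math.*, 2010.

[13] T. Kaufman and I. Oppenheim, "Construction of new local spectral high dimensional expanders," *Proc. STOC*, 2018.

[14] I. Dinur, S. Evra, R. Livne, A. Lubotzky and S. Mozes, "Locally testable codes with constant rate, distance, and locality," *Proc. STOC*, 2022.

[15] P. Panteleev and G. Kalachev, "Asymptotically good quantum and locally testable classical LDPC codes," *Proc. STOC*, 2022.

[16] N. Pippenger, "Self-routing superconcentrators," *J. Comput. Syst. Sci.*, 1996.

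[17] G. Asharov, W.-K. Lin and E. Shi, "Sorting short keys in circuits of size $o(n\log n)$," *Proc. SODA*, 2021.

[18] M. Capalbo, O. Reingold, S. Vadhan and A. Wigderson, "Randomness conductors and constant-degree lossless expanders," *Proc. STOC*, 2002.

[19] G. Zémor, "On expander codes," *IEEE Trans. Inf. Theory*, 2001.

[20] N. Alon, J. Edmonds and M. Luby, "Linear time erasure codes with nearly optimal recovery," *Proc. FOCS*, 1995.

[21] G. D. Forney, *Concatenated Codes*, MIT Press, 1966.

[22] K. E. Batcher, "Sorting networks and their applications," *Proc. AFIPS Spring Joint Computer Conf.*, 1968.
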